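\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\p}{\partial}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Holomorphic spheres and the homotopy action of symplectomorphism groups}
\author{Claude}
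\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\it
Let $(M,\omega)$ be any closed symplectic manifold, and let $f:M\to Q$ be constant on all $J$-holomorphic spheres for one tame $J$. We prove that the map $\Ham(M,\omega)\to\Map(M,Q)$, $\psi\mapsto f\circ\psi$, vanishes on all rational homotopy groups. In particular, if one tame $J$ has no spheres, then every homotopy class in $\Ham(M,\omega)$ has finite order among the self homotopy equivalences of $M$. This applies to all minimal $4$-manifolds which are not rational or ruled, to hyperk\"ahler manifolds and to symplectically aspherical manifolds. The proof uses a parametric Gromov-Witten invariant with values in the homology of a loop space. As an application, the ranks of the homotopy groups of the space of symplectic forms isotopic to a given one grow at least exponentially on the $K3$ surface, and on $S^2\times S^2\times K3$ for every ratio of the areas of the two spheres.
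\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold. Consider the inclusions
$$\Ham(M,\omega)\subset\Symp_0(M,\omega)\subset\Diff_0(M)\subset\Aut(M),$$
where $\Symp_0=\Symp\cap\Diff_0$ and $\Aut(M)$ is the space of self homotopy equivalences. We address two questions about them.
\begin{description}
\item[(1)] Which families of self-maps of $M$ can be deformed to families of symplectomorphisms?
\item[(2)] How far is $\Symp_0(M,\omega)$ from $\Diff_0(M)$?
\end{description}
The second question is about the base of the homotopy fibration of Kronheimer \cite{K} and McDuff \cite{M2},
\begin{equation}\label{fib}
\Symp_0(M,\omega)\longrightarrow\Diff_0(M)\longrightarrow\Aa_\omega .
\end{equation}
Here $\Aa_\omega$ is the space of almost complex structures tamed by some form isotopic to $\omega$. It is homotopy equivalent to the space of such forms.

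Abreu-McDuff \cite{AM}, L\^e-Ono \cite{LO} and Bu\c se \cite{B} produce homotopy classes of symplectomorphisms from the holomorphic spheres which occur in families of almost complex structures. We prove a result in the opposite direction, valid for every $M$: a Hamiltonian family which is rationally nontrivial in $\Aut(M)$ can only exist in the presence of holomorphic spheres.

\medskip
\noindent{\bf Outline of the methods}

Put $S^1=\R/\Z$. A class in $\pi_k\Ham(M,\omega)$ is represented by a smooth family $\phi=(\phi_{z,\theta})_{z\in Z,\,\theta\in S^1}$ of loops based at the identity. Here $Z$ is a point if $k=1$. If $k\ge2$ then $Z=S^{k-1}$ and the loop at the base point of $Z$ is constant. Let $H_{z,\theta}$ be the generating Hamiltonians, and let
$$L(\phi)=\max_{z\in Z}\int_0^1\big(\max_M H_{z,\theta}-\min_M H_{z,\theta}\big)\,d\theta$$
be the largest Hofer length of these loops. Our main theorem is the following.

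\begin{theorem}\label{main}
Let $J$ be an $\omega$-tame almost complex structure, $f:M\to Q$ a continuous map to a CW complex, and $\phi$ a representative of a class in $\pi_k\Ham(M,\omega)$, $k\ge1$. Assume that $f$ is constant on every $J$-holomorphic sphere of area at most $L(\phi)$. Then $f\circ\phi$ has finite order in $\pi_k(\Map(M,Q),f)$.
\end{theorem}

For instance, $M$ may be K\"ahler and $f$ any holomorphic map to a variety without rational curves. Taking $f$ to be the identity gives an existence theorem: if $\phi$ has infinite order in $\pi_k\Aut(M)$, then {\it every} tame $J$ has a nonconstant sphere of area at most $L(\phi)$. This bound is sharp (subsection \ref{sub42}).

We call $(M,\omega)$ {\it sphere-free} if some tame $J$ has no nonconstant holomorphic sphere. The following manifolds are sphere-free:
\begin{itemize}
\item all minimal symplectic $4$-manifolds which are not rational or ruled;
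\item closed hyperk\"ahler manifolds, with any of their K\"ahler forms $\omega_I$;
\item K\"ahler manifolds without rational curves, and smooth hypersurfaces of degree at least $2n+1$ in $\C P^{n+1}$;
\item all manifolds with $\omega|_{\pi_2(M)}=0$.
\end{itemize}
For these we obtain a complete answer to question {\bf (1)}, up to torsion, on the homotopy groups of positive degree.

\begin{corollary}\label{free}
Let $(M,\omega)$ be sphere-free.

{\bf i)} The map $\pi_k\Ham(M,\omega)\to\pi_k\Aut(M)\otimes\Q$ is zero for all $k\ge1$.

{\bf ii)} The map $\pi_k\Symp_0(M,\omega)\to\pi_k\Aut(M)\otimes\Q$ is zero for $k\ge2$. For $k=1$ its kernel consists exactly of the loops with zero flux.

{\bf iii)} Every Hamiltonian fibration with fiber $(M,\omega)$ over a sphere becomes fiber homotopy trivial after pull-back by a map of nonzero degree.
\end{corollary}

In section {\bf 2} we define a parametric Gromov-Witten invariant with values in the homology of a space of loops in $Q$. The curves we count may bubble. Since $f$ contracts the bubbles which meet a marked circle, each curve still determines a loop in $Q$, continuously. We compute the invariant in two ways. One computation gives the class swept out by the orbits of $\phi^{-1}$, and the other gives the class of the constant loops.

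In section {\bf 3} we use spheres of self-intersection $-2$ to construct many families of diffeomorphisms of a $4$-manifold which are independent in $\pi_*\Aut\otimes\Q$.

In section {\bf 4} we show that the homology class of section {\bf 2} detects rational homotopy classes of maps, with no assumption on fundamental groups. This proves theorem \ref{main}. Together with section {\bf 3} it gives the following answer to question {\bf (2)}. Let $\ell_k$ be the dimension in degree $k$ of the free graded Lie algebra on three generators of degree one, so that $\ell_k\sim3^k/k$.

\begin{theorem}\label{growth}
Let $X$ be a closed, simply connected, minimal symplectic $4$-manifold which is not rational and which contains a smoothly embedded $E_8$ plumbing of $(-2)$-spheres. Let $N$ be any closed connected symplectic manifold, possibly a point, and give $M=N\times X$ the product form $\omega$. Then for all $k\ge2$
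$$\dim\ {\rm coker}\big(\pi_k\Symp_0(M,\omega)\otimes\Q\to\pi_k\Diff_0(M)\otimes\Q\big)\ge\ell_k .$$
In particular $\dim\pi_k(\Aa_\omega)\otimes\Q\ge\ell_k$.
\end{theorem}

One may take for $X$ the $K3$ surface with any symplectic form, or a K\"ahler elliptic surface $E(n)$ with $n\ge2$. With $N=(S^2\times S^2,\sigma\oplus\lambda\sigma)$ one gets the manifolds studied in \cite{B}, and the bound holds for every $\lambda$.

Earlier general restrictions on $\Ham$ are mostly cohomological. Building on Seidel \cite{S} and Lalonde-McDuff-Polterovich \cite{LMP}, McDuff \cite{M1} proved that Hamiltonian fibrations over $S^2$ split additively in rational cohomology, and as rings when certain fiberwise invariants vanish. Lalonde-McDuff \cite{LM} deduced that $H_*(\Ham)$ acts trivially on $H_*(M)$ in positive degrees. No splitting statement for cohomology can imply theorem \ref{growth}, because the cohomology ring of an $X$-bundle over $S^{k+1}$ splits automatically when $k\ge4$. For question {\bf (2)}, Kronheimer \cite{K} found nontrivial families of forms on certain surfaces, and Smirnov \cite{Sm} and Lin \cite{Li} found loops of diffeomorphisms which are not symplectic. The closest recent work known to us is that of Smith-Ward \cite{SW}. They use Gromov-Witten classes in mapping spaces to show that certain families of diffeomorphisms are not homotopic to symplectic ones, even through homotopy equivalences.

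Several ingredients have earlier sources. The long cylinder argument goes back to Gromov, Floer and Hofer \cite{H}. Loop spaces were brought into Floer theory as coefficients by Barraud-Cornea \cite{BC}, and were used by Porcelli \cite{Po} to study the monodromy of relatively exact Lagrangians. Lemma \ref{detect} extends a theorem of F\'elix-Thomas \cite{FT}, who treat the identity map of a simply connected manifold. Lower bounds for $L(\phi)$ in terms of quantum homology are due to Savelyev \cite{Sa}.

Our results concern homotopy groups modulo torsion. We do not prove that Hamiltonian fibrations with sphere-free fiber are rationally trivial over an arbitrary base.

\section{Parametric GW invariants with values in a loop space}

All homology and cohomology groups have rational coefficients. In this section $J$, $f$ and $\phi$ satisfy the hypotheses of theorem \ref{main}, and $L=L(\phi)$. Since $M$ is compact and connected, we may assume that $Q$ is a finite connected complex, and we give it a metric. Put $Y=Z\times M$, $m=\dim Y$ and
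$$\Ll=\{(z,x,\gamma)\mid (z,x)\in Y,\ \gamma:S^1\to Q,\ \gamma(0)=f(x)\}.$$
The fibration $\rho:\Ll\to Y$ has two sections, whose loops at $(z,x)$ are
$$c_0:\ t\mapsto f(x),\qquad c_\phi:\ t\mapsto f(\phi_{z,t}^{-1}(x)).$$

\begin{theorem}\label{loops}
$(c_\phi)_*[Y]=(c_0)_*[Y]$ in $H_m(\Ll)$.
\end{theorem}

\subsection{Definition and properties}

Since $Q$ is a neighborhood retract in a Euclidean space, there is an $\epsilon>0$ such that loops of diameter less than $\epsilon$ can be contracted to their base points, continuously in the loop. Fix such an $\epsilon$.

\begin{lemma}\label{neck}
There is an $R>1$ with the following property. If $w:[-R,R]\times S^1\to M$ is $J$-holomorphic of area at most $L$, then $f(w([-1,1]\times S^1))$ has diameter less than $\epsilon$.
\end{lemma}

\proof{} Otherwise there are counterexamples $w_\nu$ with $R_\nu\to\infty$. By Gromov compactness \cite[Ch.~4, 5]{MS}, a subsequence converges away from finitely many points to a $J$-holomorphic cylinder of area at most $L$, and trees of spheres bubble off at those points. The limit cylinder extends to a sphere by removal of singularities. Together with the bubbles it forms a connected union $C$ of spheres, each of area at most $L$. Hence $f$ is constant on $C$. The sets $w_\nu([-1,1]\times S^1)$ eventually lie in any given neighborhood of $C$, which is a contradiction.
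\QED

\noindent{\bf The family of almost complex structures}

Fix $R$ as in the lemma, and regard $\R\times S^1$, with coordinates $(s,\theta)$, as $S^2$ without its poles. Choose the following smooth data:
\begin{itemize}
\item a function $\beta(s)$ which is $1$ for $|s|\le R$, is $0$ for $|s|\ge R+1$, and is monotone on each of the two remaining intervals;
\item a function $\chi:\R\to[0,1]$ with $\chi(\tau)=0$ for $\tau\le0$ and $\chi(\tau)=1$ for $\tau\ge1$;
\item $\omega$-tame structures $J_{z,s,\theta}$ with
\begin{equation}\label{J}
J_{z,s,\theta}=(\phi_{z,\theta})_*J\ \text{ for }|s|\le R,\qquad J_{z,s,\theta}=J\ \text{ for }|s|\ge R+1 .
\end{equation}
\end{itemize}
The last choice is possible because the space of tame structures is contractible. We make no assumption about spheres for $R<|s|<R+1$.

Let $V_{z,\theta}$ be the vector field generating $\phi_{z,\theta}$, with $\omega(V,\cdot)=dH$. Define an almost complex structure $\widehat J_{z,\tau}$ on $S^2\times M$ to be $J_{z,s,\theta}$ on $TM$ and to send $\p_s$ to $\p_\theta+\chi(\tau)\beta(s)V_{z,\theta}$. Near the poles it is the product structure. The projection to $S^2$ is holomorphic, and the graph of $u:S^2\to M$ is holomorphic exactly when
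\begin{equation}\label{floer}
\p_su+J_{z,s,\theta}(u)\big(\p_\theta u-\chi(\tau)\beta(s)V_{z,\theta}(u)\big)=0 .
\end{equation}
If $\sigma$ is an area form on $S^2$ and $\kappa$ is large, then $\kappa\sigma\oplus\omega$ tames all the $\widehat J_{z,\tau}$.

To place ourselves in the standard setting of a single closed manifold, we put the parameters inside a torus. Let $K=(-2,2)^j$, with first coordinate $\tau$, where $j\ge1$ and $j+\dim Z$ is even. Embed $Z\times\overline K$ with codimension zero in a flat K\"ahler torus $T$. Extend the family $\widehat J_{z,\tau}$ to a smooth family $(\widehat J_y)_{y\in T}$ tamed by $\kappa\sigma\oplus\omega$. Then
$$W=T\times S^2\times M$$
is a closed symplectic manifold, and its product form tames the structure $J_T\oplus\widehat J_y$.

Let $\Mm$ be the moduli space of genus zero stable maps to $W$ with one marked point, in the class $[{\rm pt}\times S^2\times{\rm pt}]$. It is compact, it has an evaluation map $ev:\Mm\to W$, and its virtual dimension is $\dim W=m+j+2$.

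Each stable map lies over a single point $y\in T$. Suppose that $y\in Z\times K$. Then one component is the graph of a solution $u$ of (\ref{floer}). The other components, which we call bubbles, lie in fibers $\{y\}\times\{p\}\times M$.

\medskip
\noindent{\bf Energy and regularity}

\begin{lemma}\label{energy}
For a stable map over $y\in Z\times K$, put
$$E(u)=\int\omega(\p_su,J_{z,s,\theta}\,\p_su)\,ds\,d\theta\ \ge0 .$$
Then the sum of $E(u)$ and the areas of the bubbles is at most $\chi(\tau)L$.
\end{lemma}

\proof{} By (\ref{floer}) and integration by parts,
$$E(u)=\int\omega(\p_su,\p_\theta u-\chi\beta V)\,ds\,d\theta=\int u^*\omega-\chi\int\beta'(s)H_{z,\theta}(u)\,ds\,d\theta .$$
Since $\beta$ rises once from $0$ to $1$ and falls once to $0$, the last term, with its sign, is at most $\chi L$. The sum of $\int u^*\omega$ and the areas of the bubbles is the value of $\omega$ on $[S^2\times{\rm pt}]$, which is zero.
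\QED

\begin{lemma}\label{regular}
Over the part of $Z\times K$ where $\tau<0$, the stable maps are the graphs of the constant maps, with an arbitrary marked point. They are regular and have no automorphisms.
\end{lemma}

\proof{} The first statement follows from lemma \ref{energy}, and the graphs are embedded. The linearized operator at the graph of the constant $x$ is triangular. On $T_yT\oplus TS^2$ it is the standard Cauchy-Riemann operator, which is onto. On $T_xM$ it is $\zeta\mapsto\p_s\zeta+J_{z,s,\theta}(x)\p_\theta\zeta$, which has index $\dim M$. An element of the kernel has energy $\int\zeta^*\omega_x=0$, so it is constant. Thus the kernel has dimension $\dim M$ and the operator is onto.
\QED

\noindent{\bf The virtual class}

We use only the following property of the virtual fundamental class. See Pardon \cite[\S\S5, 9]{P}; it can also be read off from the global Kuranishi charts of \cite{AMS,HS}.

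\begin{theorem}\label{vir}
Let $\Mm$ be the moduli space of stable maps of a fixed type to a closed symplectic manifold with a tame almost complex structure, and let $d$ be its virtual dimension. There is a linear map $[\Mm]^{vir}:\check H^d(\Mm)\to\Q$ on \v Cech cohomology with the following property. If an open set $\Oo'\subset\Mm$ consists of regular maps with smooth domain and no automorphisms, then the composite $\check H^d_c(\Oo')\to\check H^d(\Mm)\to\Q$ is integration over the oriented manifold $\Oo'$.
\end{theorem}

\noindent{\bf The loop of a stable map}

Let $v\in\Mm$ lie over $y\in Z\times K$, and let $p=(s,\theta)$ with $|s|<R$. The part of the image of $v$ over $p$ is a connected subset $C_{v,p}\subset M$, consisting of $u(p)$ and the bubbles over $p$. By (\ref{J}) and lemma \ref{energy}, the map $\phi_{z,\theta}^{-1}$ takes these bubbles to $J$-holomorphic spheres of area at most $L$. Therefore $f\circ\phi_{z,\theta}^{-1}$ is constant on $C_{v,p}$. Denote its value by $g_v(p)$.

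\begin{lemma}\label{cont}
The map $(v,p)\mapsto g_v(p)$ is continuous.
\end{lemma}

\proof{} Let $v_\nu\to v$ and $p_\nu\to p$, and choose $x_\nu\in C_{v_\nu,p_\nu}$. Gromov convergence implies Hausdorff convergence of the images. Hence every limit point of the $x_\nu$ lies in $C_{v,p}$, and $g_{v_\nu}(p_\nu)\to g_v(p)$.
\QED

Let $D\subset S^2$ be the disc $s^2+\theta^2<1/16$, and consider the open set
$$\Oo=ev^{-1}\big((Z\times K)\times D\times M\big)\subset\Mm .$$
For $v\in\Oo$ with $ev(v)=(y,(s,\theta),x)$, put
$$\Lambda(v)=\big(z,\ \phi_{z,\theta}^{-1}(x),\ t\mapsto g_v(s,\theta+t)\big).$$
Since $x\in C_{v,(s,\theta)}$, this is a point of $\Ll$. By lemma \ref{cont} the map $\Lambda:\Oo\to\Ll$ is continuous. The space $\Ll$ has the homotopy type of a CW complex, so its singular cohomology classes pull back to \v Cech classes on $\Oo$.

The projection $q:\Oo\to K\times D$ is proper, because $\Mm$, $Z$ and $M$ are compact. Let $\eta\in H_c^{j+2}(K\times D)$ be the orientation class.

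\begin{definition}
For $\xi\in H^m(\Ll)$ put $PGW_\phi(\xi)=[\Mm]^{vir}(\Lambda^*\xi\cup q^*\eta)$. The product is taken in $\check H_c^{m+j+2}(\Oo)$ and extended by zero to $\Mm$.
\end{definition}

\subsection{The computation of PGW}

\proof{ of theorem \ref{loops}} Let $\Oo_-$ and $\Oo_+$ be the open subsets of $\Oo$ where $\tau<0$ and $\tau>1$ respectively. The class $\eta$ is the extension by zero of the orientation class of either of the corresponding subsets of $K\times D$. So $PGW_\phi(\xi)$ can be computed from a compactly supported class on $\Oo_-$, and also from one on $\Oo_+$.

{\bf Claim 1.} $PGW_\phi(\xi)=\pm\langle\xi,(c_\phi)_*[Y]\rangle$.

By lemma \ref{regular}, $\Oo_-$ is regular and $ev$ identifies it with the product of $Y$ and the ball $(K\cap\{\tau<0\})\times D$. On a copy of $Y$ over the center of $D$, the map $\Lambda$ is $c_\phi$. The claim follows from theorem \ref{vir}.

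{\bf Claim 2.} If $c_0^*\xi=0$ then $PGW_\phi(\xi)=0$.

Let $v\in\Oo_+$. For $|s|\le R$ we have $\chi\beta=1$, so (\ref{J}) and (\ref{floer}) say that
$$w(s,\theta)=\phi_{z,\theta}^{-1}(u(s,\theta))$$
is $J$-holomorphic. Its area is at most $E(u)\le L$, and $g_v=f\circ w$. By lemma \ref{neck} the loop of $\Lambda(v)$ has diameter less than $\epsilon$. Hence $\Lambda$ is homotopic on $\Oo_+$ to $c_0\circ\rho\circ\Lambda$, and $\Lambda^*\xi$ vanishes on $\Oo_+$. This proves the claim.

Now let $\xi\in H^m(\Ll)$ be arbitrary, and apply both claims to $\xi-\rho^*c_0^*\xi$. Since $\rho\circ c_\phi$ is the identity, we get $\langle\xi,(c_\phi)_*[Y]\rangle=\langle\xi,(c_0)_*[Y]\rangle$.
\QED

\section{Spheres of square $-2$ and families of diffeomorphisms}

This section is purely topological. We prove the following.

\begin{proposition}\label{diff}
Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b_2(X)\ge9$ which contains an $E_8$ plumbing of $(-2)$-spheres. Then the image of $\pi_k\Diff_0(X)\otimes\Q$ in $\pi_k\Aut(X)\otimes\Q$ has dimension at least $\ell_k$, for all $k\ge1$.
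\end{proposition}

\subsection{The action on the homology of the loop space}

Choose a base point outside the plumbing. Put $U=H_*(\Omega X)$, the enveloping algebra of $\pi_*(\Omega X)\otimes\Q$. Its degree one part is $U_1=\pi_2(X)\otimes\Q=H_2(X)$. We recall two standard facts; see \cite{HL} and \cite{BM}.

First, $U$ is the tensor algebra on $H_2(X)$ modulo the single relation $\sum g^{ij}x_ix_j=0$. Here $(x_i)$ is a basis and $(g^{ij})$ is the inverse of the intersection matrix.

Second, let $\Aut_*(X)$ be the space of based self-equivalences. The graded Lie algebra $\pi_*\Aut_*(X)\otimes\Q$, with the Samelson product, acts on $U$ by derivations. The action is given by Whitehead products in the total space of the universal $X$-fibration with a section. It has these properties.
\begin{itemize}
\item A loop $\psi_t$ sends $x\in\pi_2(X)$, up to sign, to the class of the loop $\psi_t\circ x$ in $\pi_1(\Omega^2X)\cong\pi_3(X)$.
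\item The kernel of $\pi_k\Aut_*(X)\to\pi_k\Aut(X)$ acts by inner derivations. Indeed it is the image of $\pi_{k+1}(X)$, and the universal fibration pulls back over $X$ to $X\times X\to X$ with the diagonal section.
\end{itemize}

The loops in the next lemma are of the kind studied in \cite{K,Sm,Li}.

\begin{lemma}\label{twist}
Let $\delta$ be the class of an embedded sphere of square $-2$ which misses the base point. There is a loop of diffeomorphisms, supported near this sphere, which acts on $x\in U_1$ by $x\mapsto\pm(x\cdot\delta)\,\delta^2$.
\end{lemma}

\proof{} A tubular neighborhood of the sphere is $\SO(3)\times_{U(1)}D^2$. Each level set of the radius $r>0$ is a copy of $\SO(3)$, and rotation of the fibers is right multiplication by $U(1)$. The loop which goes twice around $U(1)$ is contractible in $\SO(3)$. Choose a smooth family of based loops $g_{r,t}$ which equals this double loop for $r\le1/3$ and is constant for $r\ge2/3$. Let $\psi_t$ be right multiplication by $g_{r,t}$ on the level $r$, and the identity on the zero section and outside the neighborhood.

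Represent $x$ by a sphere which meets the neighborhood in finitely many fiber discs. The loop $\psi_t\circ x$ is constant away from these discs, so its class in $\pi_3(X)$ is a sum of one contribution for each disc. Left multiplication by $\SO(3)$ commutes with $\psi_t$ and is transitive on fibers. So the contributions agree up to the signs of the intersections, and $x\mapsto(x\cdot\delta)\mu$ for a fixed $\mu\in U_2$.

To find $\mu$, represent $\delta$ by the zero section, joined to the base point by a path which enters the neighborhood radially. The zero section is fixed by $\psi_t$. The path sweeps out the sphere $(r,t)\mapsto g_{r,t}U(1)$ in $\SO(3)/U(1)$. This sphere has degree $\pm1$, since the boundary map $\pi_2(\SO(3)/U(1))\to\pi_1(U(1))$ is multiplication by $2$. Thus $\psi_t\circ\delta$ is the image of $\pm\delta$ under the boundary map $\pi_2(X)\to\pi_1(\Omega^2X,\delta)$ of the evaluation fibration. That map is the Whitehead product with $\delta$. Hence $-2\mu=\pm[\delta,\delta]=\pm2\delta^2$.
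\QED

\subsection{A free Lie algebra of derivations}

\proof{ of proposition \ref{diff}} Let $E\subset H_2(X)$ be the span of the plumbing. The reflection in each of its eight spheres is induced by a Dehn twist supported near that sphere. The Weyl group is transitive on roots, so every root $\delta$ of $E_8$ is represented by an embedded sphere, and lemma \ref{twist} applies to it.

{\bf Claim 1.} The cubes of the roots span ${\rm Sym}^3E$.

Let $P$ be a real cubic form vanishing on all roots. The average of $P^2$ over the Weyl group is an invariant of degree $6$. The two lowest degrees of basic invariants of $E_8$ are $2$ and $8$, so this average is a multiple of the cube of the quadratic form. It vanishes on the roots, so it is zero. It is a sum of squares, so $P=0$. This proves the claim.

From now on we extend scalars to $\C$. Choose independent vectors $a_1,a_2,a_3,e\in E\otimes\C$ with
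$$a_i\cdot a_l=0,\qquad a_i\cdot e=0,\qquad e\cdot e=1 .$$
The expression $(x\cdot\delta)\delta^2$ is cubic in $\delta$. By claim 1 and polarization, there are complex linear combinations of the loops of lemma \ref{twist} which act by derivations $D_1,D_2,D_3$ with
$$D_i(x)=(x\cdot a_i)\,e^2+(x\cdot e)(a_ie+ea_i),\qquad x\in U_1 .$$
In particular $D_i(a_l)=0$ and $D_i(e)=[a_i,e]$.

The vectors $a_1,a_2,a_3,e$ lie in a nondegenerate subspace of dimension $7$. Since $b_2\ge9$, its orthogonal complement contains a hyperbolic pair $b,b'$. Take a basis of $U_1$ consisting of $b,b'$ and a basis of their orthogonal complement which includes $a_1,a_2,a_3,e$. The relation of $U$ reads
$$bb'=-b'b+(\text{words in the other letters}).$$
The word $bb'$ does not overlap itself. By the diamond lemma, the words not containing $bb'$ form a basis of $U$.

{\bf Claim 2.} The $D_i$ generate a free graded Lie algebra, and no nonzero homogeneous element of it is an inner derivation.

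We have
$$D_{i_1}\cdots D_{i_k}(e)=\pm[a_{i_k},[\dots,[a_{i_1},e]\dots]] .$$
The only word on the right which ends in $e$ is $a_{i_k}\cdots a_{i_1}e$. So the monomials in the $D_i$ are linearly independent, and the Lie algebra is free.

An element of degree $k$ of this Lie algebra kills $a_1$ and $a_2$. If it is the bracket with $y\in U_k$, then $a_1y=\pm ya_1$. Suppose that $y$ contains a basis word other than $a_1^k$. Among such words choose one, $w$, with the fewest initial letters $a_1$. Then $wa_1$ occurs in $ya_1$ but not in $a_1y$, which is impossible. So $y$ is a multiple of $a_1^k$. In the same way it is a multiple of $a_2^k$, and therefore $y=0$. This proves the claim.

Iterated Samelson products of our loops lie in the group of diffeomorphisms fixing the base point. By claim 2, those of degree $k$ span a space of dimension at least $\ell_k$ in the derivations of $U$ modulo inner ones. Hence they span a space of at least this dimension in $\pi_k\Aut(X)\otimes\C$.
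\QED

\section{Almost complex structures and symplectomorphism groups}

\subsection{From homology of loop spaces to homotopy classes of maps}

Let $Y$ be a closed connected oriented $m$-manifold and $g:Y\to Q$ a map to a CW complex. Let $\Ll\to Y$ be the fibration whose fiber at $y$ is the space of loops based at $g(y)$. Homotopy classes of sections form a group under concatenation, with unit the section $c_0$ of constant loops.

\begin{lemma}\label{detect}
If a section $c$ satisfies $c_*[Y]=(c_0)_*[Y]$ in $H_m(\Ll)$, then $c$ has finite order.
\end{lemma}

\proof{} The class $(c_0)_*[Y]$ is nonzero and is carried by the component of contractible loops. So $c$ takes values in this component, and we replace $\Ll$ by it. The fiber $G$ is now a connected loop space.

Let $\Psi_n:\Ll\to\Ll$ traverse each loop $n$ times, and put $\Psi=\Psi_2$. By the Milnor-Moore theorem \cite{MM}, $H_*(G)$ is the enveloping algebra of $\pi_*(G)\otimes\Q$. On the graded piece of length $w$ of the Poincar\'e-Birkhoff-Witt filtration, $\Psi$ acts by $2^w$. Write $(\cdot)^{(2)}$ for the generalized eigenspace of $\Psi$ with eigenvalue $2$. Then the Hurewicz map is an isomorphism
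\begin{equation}\label{hur}
\pi_n(G)\otimes\Q\cong H_n(G)^{(2)},\qquad n\ge0 .
\end{equation}

Choose a handle decomposition $\emptyset=Y_0\subset Y_1\subset\dots\subset Y_r=Y$, with one handle added at each step. Let $A_n(i)$ be the $n$-th homotopy group, based at $c_0$, of the space of sections over $Y_i$. It is abelian for $n\ge1$. Put
$$B_n(i)=H_{m+n}(\Ll|_{Y_i},\Ll|_{\p Y_i}).$$
Define $h:A_n(i)\to B_n(i)$ by
$$h(c)=c_*[Y_i]-(c_0)_*[Y_i]\quad(n=0),\qquad h(c)=c_*[S^n\times Y_i]\quad(n\ge1).$$
For $n\ge1$ this is a homomorphism, since it factors through the Hurewicz map of the space of sections. Its image lies in $B_n(i)^{(2)}$, because $\Psi_*h(c)=h(2c)=2h(c)$.

Let the $i$-th handle be $\Delta=D^p\times D^{m-p}$. There is a diagram with exact rows
$$\begin{array}{ccccccccc}
A_{n+1}(i-1)&\to&\pi_{n+p}G&\to&A_n(i)&\to&A_n(i-1)&\to&\pi_{n+p-1}G\\
\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
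B_{n+1}(i-1)&\to&H_{n+p}G&\to&B_n(i)&\to&B_n(i-1)&\to&H_{n+p-1}G
\end{array}$$
in which we omit the last column if $n=0$. The top row is the homotopy sequence of the restriction of sections from $Y_i$ to $Y_{i-1}$, whose fiber is $\Omega^pG$. The bottom row is the homology sequence of the part of $\Ll$ over the triple $(Y_i,\Delta\cup\p Y_i,\p Y_i)$. Excision identifies its terms, since the pair $(\Delta\cup\p Y_i,\p Y_i)$ may be replaced by $(\Delta,D^p\times\p D^{m-p})$. The vertical maps are $h$ and the Hurewicz maps.

The diagram commutes up to sign. Indeed, modifying the trivial family over $\Delta$ by $x\in\pi_{n+p}G$ changes its cycle by the product of $x$ with the cocore $D^{m-p}$. Likewise, the obstruction to extending a family over $\Delta$ has as Hurewicz image the class of that family on $S^n\times\p D^p$.

The bottom row is $\Psi$-equivariant. By induction on $i$, each of its terms is annihilated by a product of operators $\Psi-2^w$. So the row stays exact on passing to generalized eigenspaces. Now (\ref{hur}), the five lemma and induction on $i$ give isomorphisms
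\begin{equation}\label{iso}
h:A_n(i)\otimes\Q\cong B_n(i)^{(2)},\qquad n\ge1 .
\end{equation}

Finally we show by induction on $i$ that any $c\in A_0(i)$ with $h(c)=0$ has finite order. By the inductive hypothesis some power $c^d$ is trivial over $Y_{i-1}$, so $c^d$ is the image of an element $x\in\pi_pG$. We have $h(c^d)=(\Psi_d)_*h(c)=0$. Hence the Hurewicz image of $x$ comes from $B_1(i-1)^{(2)}$. By (\ref{hur}) and (\ref{iso}), a nonzero multiple of $x$ comes from $A_1(i-1)$. So a power of $c^d$ is trivial. The case $i=r$ is the lemma.
\QED

\proof{ of theorem \ref{main}} Apply lemma \ref{detect} to $Y=Z\times M$ and $g(z,x)=f(x)$. By theorem \ref{loops}, the section $c_\phi$ has finite order. Sections of $\Ll$ are the same as maps $Z\to\Omega(\Map(M,Q),f)$, and $c_\phi$ corresponds to $f\circ\phi^{-1}$. For maps from a sphere into a loop space, based homotopy classes inject into free ones. Therefore $f\circ\phi^{-1}$ has finite order in $\pi_k(\Map(M,Q),f)$. Since $\phi^{-1}$ represents the negative of the class of $\phi$, the theorem follows.
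\QED

\subsection{Consequences for the symplectomorphism groups}\label{sub42}

\proof{ of corollary \ref{free}} Part {\bf (i)} is theorem \ref{main} with $f$ the identity. Part {\bf (iii)} follows by applying it to the clutching map; over $S^1$ the fibration is already trivial, because $\Ham$ is connected.

For {\bf (ii)}, recall that $\pi_k\Ham=\pi_k\Symp_0$ for $k\ge2$, and that $\pi_1\Ham$ is the kernel of the flux homomorphism $\pi_1\Symp_0\to H^1(M;\R)$. The flux of a loop is the integral of $\omega$ over the tori it sweeps out, so it factors through $\pi_1\Aut(M)$. Hence a loop with nonzero flux has infinite order there.
\QED

We now justify the list of sphere-free manifolds in the introduction. These facts are known, and the case $\omega|_{\pi_2(M)}=0$ is immediate.

Let $M$ be a minimal $4$-manifold, not rational or ruled, with canonical class $K_M$. For generic compatible $J$, a simple sphere has class $A$ with $K_M\cdot A\le-1$. By the adjunction formula it is either an exceptional sphere, which minimality excludes, or it satisfies $A\cdot A\ge0$. In the second case $K_M\cdot A\ge0$, which is a contradiction. For $b^+>1$ this inequality holds because $K_M$ is zero or is represented by a $J$-holomorphic curve \cite{T}. For $b^+=1$ it follows from the inequalities $K_M^2\ge0$ and $K_M\cdot[\omega]\ge0$ of \cite{Liu} and the light cone lemma.

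On a hyperk\"ahler manifold, the complex structures $I_t$ of the twistor sphere close to $I$ are tamed by $\omega_I$. The class $A$ of a nonconstant $I_t$-holomorphic curve determines $t$, as the direction of the vector of periods of the three K\"ahler forms on $A$. So all but countably many $I_t$ have no such curves.

A very general hypersurface of degree at least $2n+1$ in $\C P^{n+1}$ has no rational curves \cite{C}, and all smooth hypersurfaces of the same degree are symplectomorphic.

\medskip
\proof{ of theorem \ref{growth}} As we have just seen, $X$ has a tame structure $J_X$ without spheres. For a product structure $J_N\oplus J_X$, the projection $f:M\to X$ is constant on every holomorphic sphere. Compose $\psi\mapsto f\circ\psi$ with restriction to ${\rm pt}\times X$ to get a homomorphism
$$\Theta:\pi_k\Diff_0(M)\otimes\Q\to\pi_k\Aut(X)\otimes\Q .$$
For $k\ge2$ we have $\pi_k\Symp_0=\pi_k\Ham$, so $\Theta$ vanishes on the image of this group by theorem \ref{main}.

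On families of the form ${\rm id}_N\times\psi$, the map $\Theta$ is the natural one from $\pi_k\Diff_0(X)\otimes\Q$. The plumbing is negative definite and $b^+(X)\ge1$, so $b_2(X)\ge9$. By proposition \ref{diff}, $\Theta$ has rank at least $\ell_k$. This bounds the cokernel from below, and by (\ref{fib}) the cokernel injects into $\pi_k(\Aa_\omega)\otimes\Q$.
\QED

\noindent{\bf Observation 1:} When $N$ is a point and $k\ge4$, these classes in $\pi_k\Aa_\omega$ have finite order in the space of all almost complex structures on $X$. That space consists of the sections of a bundle with fiber homotopy equivalent to $S^2$, so its rational homotopy groups vanish in these degrees.

\medskip
\noindent{\bf Observation 2:} In theorem \ref{main}, ``at most $L(\phi)$'' cannot be replaced by ``less than $L(\phi)$''. Let $M=S^2\times S^2$, with factors of areas $1$ and $\lambda>1$. View $M$ as the second Hirzebruch surface and let $\phi$ be the circle action which rotates the fibers \cite{AM}. Then $L(\phi)=1$, and the product complex structure has no nonconstant sphere of area less than $1$. The bundle over $S^2$ clutched by the $d$-th power of $\phi$ has rational cohomology ring $\Q[a,b,y]/(a^2,b^2,y^2-d\,ab)$. For $d\ne0$ its cubic form is the product of a line and a smooth conic, whereas that of $(S^2)^3$ is a product of three lines. So $\phi$ has infinite order in $\pi_1\Aut(M)$.

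\end{document}
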